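\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}{Proposition}

\begin{document}

\title[Bi-Lipschitz Uniformization]{A Bi-Lipschitz Uniformization Theorem for Planes of Nonpositive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{30L05, 53C23, 53A10, 30C62}
\keywords{Busemann space, bi-Lipschitz map, minimal surface, product of trees, atomization}

\maketitle

\section{\bf Introduction.}

Let $X$ be a complete Riemannian surface homeomorphic to $\R^2$, with Gauss curvature $K$. Call a map between metric spaces {\it $L$-bi-Lipschitz} if it multiplies each distance by a factor between $1/L$ and $L$. A theorem of Bonk and Lang \cite{BL}, sharpening one of Fu \cite{Fu}, states that if $\int K^+<2\pi$ and $\int K^-<\infty$, then $X$ is $L$-bi-Lipschitz equivalent to the Euclidean plane, where
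$$L=\Bigl(\frac{2\pi+\int K^-}{2\pi-\int K^+}\Bigr)^{1/2}.$$
The dependence on $\int K^-$ is unavoidable. Indeed, if $X$ is a {\it Cartan--Hadamard surface}, i.e., if $K\le 0$, then the balls $B_r$ about a fixed point satisfy
\begin{equation}\label{area}
\lim_{r\to\infty}\frac{{\rm Area}(B_r)}{\pi r^2}=1+\frac1{2\pi}\int_X|K|.
\end{equation}

A theorem covering all Cartan--Hadamard surfaces therefore needs a larger family of models. A classical candidate is the family of complete, simply connected minimal surfaces in $\R^3$. Up to isometry this family is very small: the metric must satisfy Ricci's equation $\Delta\log(-K)=4K$ wherever $K\ne0$, and the total curvature is infinite or a multiple of $4\pi$ (for the latter, see \cite{O}). Our first question is whether any restriction beyond $K\le0$ survives up to bi-Lipschitz equivalence.

Two further questions make sense without smoothness. A {\it Busemann plane} is a complete geodesic metric space $(X,d)$, homeomorphic to $\R^2$, in which $t\mapsto d(\gamma_1(t),\gamma_2(t))$ is convex for any two constant-speed geodesics $\gamma_1,\gamma_2$. Examples are the ${\rm CAT}(0)$ planes, which include the Cartan--Hadamard surfaces, and the strictly convex normed planes. Is every Busemann plane bi-Lipschitz equivalent to a ${\rm CAT}(0)$ plane? Does it admit a bi-Lipschitz embedding into a finite product of trees?

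On the last question, the following is known. Sidiropoulos \cite{S} embedded planar metrics of nonpositive curvature into $L^1$ with bounded distortion, and Chalopin, Chepoi and Naves \cite{CCN} showed that Busemann planes embed into $L^1$ isometrically. Embeddings into two trees exist for certain rectangle complexes \cite{BCE} and, quasi-isometrically, for the hyperbolic plane \cite{BS}. By \cite{JL} and \cite{LS}, a geodesic plane embeds into a product of three trees, but only after $d$ is replaced by a small power $d^{\alpha}$. As far as we know, the three questions have remained unanswered, although we do not know of a place where they are stated as conjectures. We answer them with a constant which does not depend on $X$.

\begin{theorem}\label{main}
There is an absolute constant $L$ such that for every Busemann plane $X$:
\begin{enumerate}
\item[(i)] $X$ is $L$-bi-Lipschitz equivalent to a ${\rm CAT}(0)$ plane;
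\item[(ii)] $X$ admits an $L$-bi-Lipschitz embedding into a product of two $\R$-trees;
\item[(iii)] if $X$ is a Cartan--Hadamard surface, then $X$ is $L$-bi-Lipschitz equivalent to a complete immersed minimal surface in $\R^3$.
\end{enumerate}
\end{theorem}

Products carry the sum metric, and minimal surfaces carry their intrinsic metric. We note that
\begin{itemize}
\item the number of trees in (ii) is optimal, since a tree contains no circle;
\item by (ii), any $n$ points of a Busemann plane embed into Hilbert space with distortion $O(\sqrt{\log\log n})$, which is sharp (see section 4), whereas Rao's bound \cite{R} for general planar metrics is $O(\sqrt{\log n})$;
\item by (iii) and the Gauss equation, every complete, simply connected minimal surface in any $\R^N$ is $L$-bi-Lipschitz equivalent to one in $\R^3$.
\end{itemize}

All three parts come from a single family of models. A {\it branched plane} is a Riemann surface $Y$ homeomorphic to $\R^2$, together with a nonconstant holomorphic function $F:Y\to\C$ such that the length metric $|dF|$ is complete. Thus $Y$ is flat except at the critical points of $F$, and a zero of $dF$ of order $m$ is a cone point of angle $2\pi(m+1)$. By the Cartan--Hadamard theorem (\cite{BH}, II.4.1), $Y$ is ${\rm CAT}(0)$. In section 2 we reduce Theorem \ref{main} to the following statement, which is proved in section 3.

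\begin{theorem}\label{model}
For every Busemann plane $X$ there are a branched plane $(Y,F)$ and a $6000$-bi-Lipschitz homeomorphism $h:X\to Y$. If $X$ is a Cartan--Hadamard surface, one can arrange that every zero of $dF$ has order exactly two.
\end{theorem}

We have not tried to optimize the constant. The hyperbolic plane shows what $Y$ looks like. Its circle of radius $r$ grows in length at the rate $2\pi\cosh r$, which doubles between consecutive radii $\rho_k=\cosh^{-1}(2^k)$. Our construction puts $2^k$ cone points of angle $6\pi$ at distance $\rho_k$ from the origin, for $k=0,1,\dots$, and leaves the rest of the surface flat.

The proof is an atomization of the curvature. Bisecting a measure into pieces of fixed mass and replacing each piece by atoms is the method by which Yulmukhametov \cite{Y} approximated subharmonic functions by functions $\log|f|$; see also \cite{LM}. Such an approximation fails near the zeros of $f$. Covering these zeros by a second function, as we do for the minimal surface, is a device used in \cite{BLL}. Our bisection takes place in geodesic polar coordinates, with no conformal parameter; a decomposition along spheres and rays is also used in \cite{S}. The advantage is that the widths of a sector and of its flat model are increasing functions with comparable derivatives, so the errors made at different scales do not accumulate.

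The last section contains the application to finite subsets, and a solution of the quasiregular analogue of the Jacobian problem of \cite{BHS} for all weights with subharmonic logarithm on simply connected domains.

\section{\bf Reduction to branched planes.}

In this section we assume Theorem \ref{model}. Part (i) of Theorem \ref{main} is then immediate. Parts (ii) and (iii) follow from the next two lemmas. The first is essentially the classical theory of heights of a quadratic differential \cite{St}; we include a proof.

\begin{lemma}\label{trees}
Every branched plane $(Y,F)$ admits a $\sqrt2$-bi-Lipschitz embedding into a product of two $\R$-trees.
\end{lemma}

\begin{proof}
Write $F=u+iv$, and let $N$ be the countable set of values of $u$ at the cone points. For $t\notin N$, call each component of $\{u=t\}$ a {\it wall}. By completeness a wall is a local geodesic defined on all of $\R$. As $Y$ is ${\rm CAT}(0)$, it is a geodesic line. In particular it is convex, and it divides $Y$ into two components. Let $n_t(p,q)$ be the number of walls at level $t$ which separate $p$ from $q$.

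The geodesic $[p,q]$ is a finite broken line whose interior vertices are cone points. If $t\notin N\cup\{u(p),u(q)\}$, it meets $\{u=t\}$ transversally in finitely many points. By convexity these points lie on different walls. These walls separate $p$ from $q$, and no other wall at level $t$ does. Hence
$$d_u(p,q):=\int_\R n_t(p,q)\,dt=\int_{[p,q]}|du|.$$
The first expression shows that $d_u$ is a pseudometric. Defining $d_v$ in the same way, we get from the second expression
\begin{equation}\label{uv}
d_Y\le d_u+d_v\le\sqrt2\,d_Y.
\end{equation}

Now take four points $p_1,\dots,p_4$. Distinct walls are disjoint, even if their levels differ. So at most one of the three divisions of these points into two pairs is realized by a wall. Label the points so that no division other than $p_1p_2\,|\,p_3p_4$ is realized. A wall which cuts off a single point contributes equally to the three sums below. Therefore, for almost every $t$,
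$$n_t(p_1,p_2)+n_t(p_3,p_4)\le n_t(p_1,p_3)+n_t(p_2,p_4)=n_t(p_1,p_4)+n_t(p_2,p_3).$$
Integration gives the four-point condition for $d_u$. A metric space satisfying this condition embeds isometrically into an $\R$-tree (\cite{C}, Chapter 2). Apply this to the metric quotients of $(Y,d_u)$ and $(Y,d_v)$, and use (\ref{uv}).
\end{proof}

\begin{lemma}\label{minimal}
Let $(Y,F)$ be a branched plane such that every zero of $dF$ has order two. Then $Y$ is $48$-bi-Lipschitz equivalent to a complete immersed minimal surface in $\R^3$.
\end{lemma}

\begin{proof}
Identify $Y$ conformally with $\C$ or the unit disk, and let $z_1,z_2,\dots$ be the zeros of $F'$. Choose a locally finite family of disjoint closed disks $D_j=\{|z-z_j|\le r_j\}$ in $Y$, and numbers $c_j>0$, with
$$\tfrac12c_j|z-z_j|^2\le|F'(z)|\le2c_j|z-z_j|^2,\quad z\in D_j.$$
Put $\eps_j=2^{-j}r_j$ and
$$G(z):=\sum_j\frac{\eps_j}{z-z_j}.$$
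Outside $D_j$ the $j$-th term has modulus at most $2^{-j}$. Thus $G$ is meromorphic on $Y$, with simple poles at the $z_j$. Moreover $|G|\le1$ outside the disks, and $|G-\eps_j/(z-z_j)|\le1$ on $D_j$. The integrand in the Weierstrass formula
$${\rm Re}\int\bigl(1-G^2,\ i(1+G^2),\ 2G\bigr)F'\,dz$$
is holomorphic and nowhere zero. Since $Y$ is simply connected, the formula defines a minimal immersion $Y\to\R^3$ (cf.\ \cite{O}), with length element
$$ds=(1+|G|^2)\,|dF|.$$

Outside the disks, $|dF|\le ds\le2|dF|$. On $D_j$, drop the index from $c_j,\eps_j,r_j$ and write $z-z_j=te^{i\phi}$. The quantities $1+|G|^2$ and $1+\eps^2/t^2$ agree within a factor $3$. So $ds$ agrees within a factor $6$ with
$$ds_0:=c\,(t^2+\eps^2)\,|dz|.$$
Define a radial homeomorphism $t\mapsto\tilde t$ of $D_j$ by
$$\tilde t^{\,3}=\kappa\,(t^3+\eps^2t),\qquad \kappa:=(1+\eps^2/r^2)^{-1}\in[4/5,1].$$
It fixes $\partial D_j$. The pullback of $c\,|z-z_j|^2|dz|$ under this map has radial and angular parts
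$$c\kappa\,(t^2+\eps^2/3)\,|dt|\quad\hbox{and}\quad c\kappa\,(t^2+\eps^2)\,t\,|d\phi|,$$
so it agrees with $ds_0$ within a factor $4$. Use these maps on the disks and the identity elsewhere. This gives a homeomorphism $(Y,ds)\to(Y,|dF|)$ which changes lengths by a factor of at most $6\cdot4\cdot2=48$. In particular, $ds$ is complete.
\end{proof}

It remains to prove Theorem \ref{model}.

\section{\bf Construction of the flat model.}

Let $X$ be a Busemann plane. By convexity, geodesics in $X$ are unique and depend continuously on their endpoints, and balls are convex. By the Hopf--Rinow theorem, closed balls are compact. Fix an origin $o$, and write
$$|x|:=d(o,x),\qquad S_r:=\{|x|=r\}.$$
For $|x|\ge r$, let $\pi_r(x)$ be the point where $[o,x]$ meets $S_r$. A {\it ray} is an isometric map $\theta:[0,\infty)\to X$ with $\theta(0)=o$. Distinct rays may share an initial segment. Let $\Theta$ be the space of rays, with the topology of locally uniform convergence. Recall that a continuous map is {\it monotone} if its fibers are connected.

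\subsection{Outline of the proof}

We give the construction in five steps, postponing the proofs of two lemmas.

\medskip

{\em Step 1: Polar coordinates.}

\begin{lemma}\label{polar}
Let $r>0$.
\begin{enumerate}
\item[(a)] Every point of $X$ lies on a ray, and $\pi_r$ is $2$-Lipschitz on $\{|x|\ge r\}$.
\item[(b)] $S_r$ is a Jordan curve whose length is finite and at least $2r$.
\item[(c)] $\Theta$ is homeomorphic to a circle, and $\theta\mapsto\theta(r)$ is a monotone map of $\Theta$ onto $S_r$.
\end{enumerate}
\end{lemma}

Thus $\theta(r)$ runs once around $S_r$, possibly with pauses, as $\theta$ runs around $\Theta$. A {\it sector} is a closed arc $I\subset\Theta$. Its {\it width} $W_I(r)$ is the length of the path $\theta\mapsto\theta(r)$, $\theta\in I$. For fixed $r$, the width is additive under subdivision of $I$ and continuous in the endpoints of $I$. Moreover,
$$W_I(r)=\sup\sum_i d(\theta_{i-1}(r),\theta_i(r)),$$
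the supremum being over partitions of $I$. So $W_I$ is a nonnegative convex function of $r$ with $W_I(0)=0$.

We call the right derivative $W_I'(r)$ the {\it opening} of $I$. It is nondecreasing and right continuous in $r$, and additive in $I$. It is also continuous in the endpoints of $I$, because $0\le W_I'(r)\le W_I(r+1)$. Hence, at any radius, a sector can be bisected into two sectors of equal opening. By (b), $W_\Theta'(0)\ge2$.

For $I=[\alpha,\beta]$, $r\ge0$ and $0\le\tau\le1$, choose $\theta\in I$ with $W_{[\alpha,\theta]}(r)=\tau W_I(r)$, and put
$$P_I(r,\tau):=\theta(r).$$
This point does not depend on the choice of $\theta$. The next lemma says that the metric of a sector of bounded opening is locally determined, up to a bounded factor, by its width alone.

\begin{lemma}\label{sector}
Let $I$ be a sector with $W_I'\le13$ on $[0,\rho)$. Suppose that the complementary sector has width at least $t$ at each radius $t$. For $0\le r\le r'\le\rho$, set
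$$x=P_I(r,\tau),\quad y=P_I(r',\tau'),\quad \delta_I=(r'-r)+W_I(r)\,|\tau-\tau'|.$$
Then $d(x,y)\le14\,\delta_I$. If $d(x,y)<r/3$, then also $\delta_I\le29\,d(x,y)$.
\end{lemma}

\medskip

{\em Step 2: Subdivision of $X$.} Let
$$a:=\min[\pi,\ W_\Theta'(0)/2],\quad\hbox{so that}\quad 1\le a\le\pi.$$
Cut $\Theta$ at one ray and regard it as a single sector. We define radii $0=\rho_0<\rho_1<\cdots$ and successively finer partitions $\mathcal P_k$ of $\Theta$ into sectors.

At radius $\rho_k$, as long as some sector of the current partition has opening at least $2a$, bisect it into two sectors of equal opening at that radius. The total opening is finite, so this ends with a finite partition $\mathcal P_k$ whose openings at $\rho_k$ lie in $[a,2a)$. Let $\rho_{k+1}$ be the first radius at which a member of $\mathcal P_k$ has opening at least $2a$. If there is no such radius, put $\rho_{k+1}=\infty$ and stop. By right continuity, $\rho_{k+1}$ is well defined and exceeds $\rho_k$. We have
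\begin{equation}\label{openX}
1\le W_I'(r)<2\pi,\qquad I\in\mathcal P_k,\quad \rho_k\le r<\rho_{k+1}.
\end{equation}
The number of sectors in $\mathcal P_k$ increases strictly with $k$ and is at most $W_\Theta'(\rho_k)$. Hence $\rho_k\to\infty$ if the process does not stop.

The very first bisection takes place at radius $0$, and each of the two halves has width at least $t$ at radius $t$. Every later sector lies in one of these halves. So Lemma \ref{sector} applies to each $I\in\mathcal P_k$, with $\rho=\rho_{k+1}$.

\medskip

{\em Step 3: Insertion of a wedge.} We will build $Y$ from the plane $\C$, with origin $0$ and $F(z)=z$, by repeating the following operation. Suppose that the current branched plane has finitely many cone points, all at distance at most $\rho$ from the origin. Take a ray $\eta$ and slit the surface along $\eta([\rho,\infty))$. Into the slit glue an infinite flat wedge of angle $4\pi$, with apex $p=\eta(\rho)$.

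The function $F$ maps the slit isometrically onto a half-line. It extends over the wedge by winding twice around $F(p)$. The result is again a branched plane. The angle at $p$ has increased by $4\pi$, and no other angle has changed.

The ray $\eta$ is replaced by an arc of paths, which follow $\eta$ to $p$ and then run radially in the wedge. The other rays do not meet the slit beyond $p$, so they survive. All these paths make angles at least $\pi$ on both sides at each cone point through which they pass. They are therefore local geodesics, and hence rays. They form a compact family covering the new surface, so there are no other rays. It follows that the operation does not change the closed ball of radius $\rho$. Since balls are convex, it does not change distances within that ball either.

For a sector $J$ of a surface obtained by finitely many such operations, denote the width by $V_J$. The sector $J$ is a finite union of arcs of rays, each of which fills an angle $\alpha_i$ in one wedge or in the original plane. If $b_i$ is the distance from the origin to the corresponding apex, with $b_i=0$ for the original plane, then
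\begin{equation}\label{flat}
V_J(r)=\sum_i\alpha_i\max[r-b_i,0].
\end{equation}
We call $\sum_i\alpha_i$ the {\it angle} of $J$. It bounds $V_J'$ at all radii, and it equals $V_J'(r)$ for $r\ge\max_ib_i$.

\medskip

{\em Step 4: One wedge for each bisection.} We go through the bisections of Step 2 in order, assigning to each sector $I$ of $X$ a {\it partner} $J$ in the model. The partner of $\Theta$ is the whole circle of rays of $\C$, cut at one ray; its angle is $2\pi$.

Suppose that $I$ is bisected at radius $\rho$, and that its first and second halves have widths $\lambda W_I(\rho)$ and $(1-\lambda)W_I(\rho)$ there. (If $W_I(\rho)=0$, take $\lambda=1/2$.) Suppose that its partner $J$ has angle $A\in[2\pi,4\pi)$. Choose a ray $\eta\in J$ which divides $J$ into parts of widths $\lambda V_J(\rho)$ and $(1-\lambda)V_J(\rho)$; if $V_J(\rho)=0$, take any interior ray. Insert a wedge along $\eta$ with apex $\eta(\rho)$, and count its rays as part of $J$.

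Let $\xi\in[0,A]$ be the angle of the part of $J$ which precedes the wedge, and put
$$A':=(A+4\pi)/2\in[3\pi,4\pi).$$
Then $0<A'-\xi<4\pi$. Divide the enlarged sector at the ray which lies at angle $A'-\xi$ inside the wedge. Both parts have angle $A'$, and we make them the partners of the two halves of $I$. The wedge has width zero at radius $\rho$, so their widths at that radius are still $\lambda V_J(\rho)$ and $(1-\lambda)V_J(\rho)$.

Let $Y_k$ be the surface obtained after all bisections at radii $\rho_0,\dots,\rho_k$. The partners of the members of $\mathcal P_k$ partition its circle of rays, in the same cyclic order. If $J$ is the partner of $I\in\mathcal P_k$, then $3\pi\le V_J'<4\pi$ on $[\rho_k,\infty)$. With (\ref{openX}), this gives $W_I'\le V_J'\le13\,W_I'$ on $[\rho_k,\rho_{k+1})$. Consequently
\begin{equation}\label{widths}
W_I(r)\le V_J(r)\le13\,W_I(r),\qquad \rho_k\le r\le\rho_{k+1}.
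\end{equation}
Indeed, both widths vanish at $r=0$. The inequalities for the derivatives carry (\ref{widths}) from $\rho_k$ to $\rho_{k+1}$. At a bisection, both widths are multiplied by the same number, $\lambda$ or $1-\lambda$.

Lemma \ref{sector} applies to each partner $J$ in the Busemann plane $Y_k$. Its opening is less than $4\pi<13$. Its complementary sector contains the descendants of one of the first two partners, and so has width at least $3\pi t$ at radius $t$, by (\ref{flat}).

The closed ball of radius $\rho_{k+1}$ in $Y_k$ is not changed by later operations. Let $Y$ be the increasing union of these balls (or the last $Y_k$, if the process stops). Every closed ball about the origin of $Y$ is a closed ball in some $Y_k$. So $Y$ is a complete geodesic space, and it inherits a complex structure and a holomorphic function $F$ with length element $|dF|$.

\medskip

{\em Step 5: The homeomorphism.} For $I\in\mathcal P_k$ with partner $J$, define
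$$h(P_I(r,\tau)):=P_J(r,\tau),\qquad \rho_k\le r\le\rho_{k+1},\quad 0\le\tau\le1.$$
For $r>0$, the circles of radius $r$ in $X$ and $Y$ are divided into consecutive arcs of lengths $W_I(r)$ and $V_J(r)$. By (\ref{widths}), these lengths vanish simultaneously. So $h$ is a well-defined bijection between the two circles, affine in arclength on each arc. At $r=\rho_{k+1}$ the definitions coming from $\mathcal P_k$ and $\mathcal P_{k+1}$ agree, because corresponding arcs were divided in the same ratio. Thus $h:X\to Y$ is a bijection which preserves the distance to the origin.

Call the set of points $P_I(r,\tau)$ above, for fixed $k$ and $I$, a {\it cell}. The cells form a locally finite closed cover of $X$, and their images form such a cover of $Y$. Let $x,y$ lie in one cell, with $r=|x|\le|y|$. By (\ref{widths}), $\delta_I\le\delta_J\le13\,\delta_I$. Lemma \ref{sector} therefore gives
\begin{align}
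d_Y(h(x),h(y))&\le14\cdot13\cdot29\ d(x,y) &&\hbox{if } d(x,y)<r/3,\label{up}\\
d(x,y)&\le14\cdot29\ d_Y(h(x),h(y)) &&\hbox{if } d_Y(h(x),h(y))<r/3.\label{down}
\end{align}

Now let $x,y\in X$ be arbitrary. If $[x,y]$ passes through $o$, then
$$d_Y(h(x),h(y))\le|x|+|y|=d(x,y).$$
Otherwise, cut $[x,y]$ into segments shorter than one third of its distance from $o$. Each segment meets finitely many cells. Starting at its initial point, choose a cell which contains this point and also some later point of the segment, and move to the last point of the segment in that cell. Repeating this, we use no cell twice, so we reach the end in finitely many moves. Summing (\ref{up}) over all moves shows that $h$ is $6000$-Lipschitz. The same argument in $Y$, with (\ref{down}), applies to $h^{-1}$. In particular $Y$ is homeomorphic to $\R^2$, so it is a branched plane.

Finally, suppose that $X$ is a Cartan--Hadamard surface. Then $W_\Theta'(0)=2\pi$ and $a=\pi$, so there is exactly one bisection at radius $0$. Openings are now continuous in $r$. So a sector bisected at $\rho_k>0$ has opening exactly $2a$, and its halves are not bisected again at that radius. Both halves have positive width, so $0<\lambda<1$, and the new apex lies in the interior of the partner's arc. Hence the apexes are distinct, and every cone angle is $6\pi$.

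This proves Theorem \ref{model}, subject to the two lemmas.

\subsection{Proof of Lemma \ref{polar}.}

For a Cartan--Hadamard surface the lemma is standard. In general we argue as follows.

\medskip

\noindent{\bf a.} Let $x\ne o$. If $[o,x]$ could not be prolonged beyond $x$, contraction along geodesics toward $o$ would contract $X\setminus\{x\}$ within itself. This is impossible in a plane. By completeness, $[o,x]$ therefore extends to a ray.

If $r\le|x|\le|y|$, put $y^*=\pi_{|x|}(y)$. Convexity gives
$$d(\pi_r(x),\pi_r(y))\le d(x,y^*)\le d(x,y)+|y|-|x|\le2\,d(x,y).$$

\medskip

\noindent{\bf b.} The set $\{|x|<r\}$ is connected. Every component of $\{|x|>r\}$ contains the tail of a ray, and a plane has only one end. So this set is connected too. Each point of $S_r$ is accessible from both sets along a ray. By the converse of the Jordan curve theorem (\cite{N}, Chapter VI), a compact plane set with exactly two complementary domains, from both of which all its points are accessible, is a Jordan curve. Thus $S_r$ is a Jordan curve surrounding $o$.

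A sufficiently fine geodesic polygon inscribed in $S_{r+1}$ lies in $\{|x|>r\}$ and winds around $o$. It therefore meets every ray, and $\pi_r$ maps it onto $S_r$. By (a), $S_r$ has finite one-dimensional Hausdorff measure, that is, finite length. If this length were less than $2r$, then $S_r$ would lie in a ball of radius less than $r$ centered on $S_r$. Such a ball is contractible and omits $o$, which is impossible.

\medskip

\noindent{\bf c.} Let $R>r$. By (a), the map $\pi_r:S_R\to S_r$ is onto. We claim that it is monotone. If the fiber over $x$ were disconnected, there would be points $y_1,z_1,y_2,z_2$ in cyclic order on $S_R$ with $\pi_r(y_i)=x$ and $\pi_r(z_j)\ne x$. The paths
$$[y_1,x]\cup[x,y_2]\quad\hbox{and}\quad[z_1,o]\cup[o,z_2]$$
lie in the closed Jordan domain bounded by $S_R$, so they have a common point $w$. Then $|w|\ge r$, and uniqueness of geodesics gives $x=\pi_r(w)=\pi_r(z_j)$ for some $j$, a contradiction.

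The space $\Theta$ is the inverse limit of $S_1,S_2,\dots$ under these maps. By a theorem of Capel \cite{Ca}, an inverse limit of circles under monotone surjections is a circle, and its projections onto the given circles are monotone surjections. Composing with $\pi_r$ gives (c). \qed

\subsection{Proof of Lemma \ref{sector}.}

Write $I=[\alpha,\beta]$ and $W=W_I$. Choose $\theta,\theta'\in I$ with
$$W_{[\alpha,\theta]}(r)=\tau W(r),\qquad W_{[\alpha,\theta']}(r')=\tau'W(r'),$$
so that $x=\theta(r)$ and $y=\theta'(r')$. Let $H\subset I$ be the arc between $\theta$ and $\theta'$. Every subarc of $I$ has opening between $0$ and $13$ on $[0,\rho)$. Hence, in the identity
$$\tau'W(r)-W_{[\alpha,\theta']}(r)=\bigl[W_{[\alpha,\theta']}(r')-W_{[\alpha,\theta']}(r)\bigr]-\tau'\bigl[W(r')-W(r)\bigr],$$
both brackets lie between $0$ and $13(r'-r)$. Since $W_H(r)=|\tau W(r)-W_{[\alpha,\theta']}(r)|$, we obtain
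\begin{equation}\label{shear}
\bigl|\,W_H(r)-W(r)|\tau-\tau'|\,\bigr|\le13\,(r'-r).
\end{equation}
Going from $x$ to $\theta'(r)$ along $S_r$, and then to $y$ along $\theta'$, we find
$$d(x,y)\le W_H(r)+(r'-r)\le14\,\delta_I.$$

Now suppose that $\ell:=d(x,y)<r/3$, and put $t=r-\ell$, so that $t>2\ell$. The geodesic $[x,y]$ lies in $\{|z|\ge t\}$. Its image under $\pi_t$ is a path of length at most $2\ell$ in the Jordan curve $S_t$, joining $\theta(t)$ to $\theta'(t)$. So either $H$ or its complementary sector has width at most $2\ell$ at radius $t$. The complementary sector has width at least $t>2\ell$. Therefore $W_H(t)\le2\ell$, and
$$W_H(r)\le W_H(t)+13\ell\le15\ell.$$
As $r'-r\le\ell$, (\ref{shear}) gives $\delta_I\le W_H(r)+14(r'-r)\le29\ell$. \qed

\section{\bf Finite subsets and Jacobians.}

Recall that the {\it distortion} of an embedding is the product of its Lipschitz constant and that of its inverse.

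\begin{proposition}
Let $n\ge3$. Every $n$-point subset of a Busemann plane embeds into Hilbert space with distortion $O(\sqrt{\log\log n})$, and into $\ell_1^m$, $m=O(\log n)$, with distortion $O(1)$. The constants are absolute. The order $\sqrt{\log\log n}$ cannot be improved.
\end{proposition}

\begin{proof}
Any $n$ points of an $\R$-tree span a weighted tree with at most $2n$ vertices. For weighted trees, the first assertion is a theorem of Matou\v sek \cite{M}, and the second is a theorem of Lee, de Mesmay and Moharrami \cite{LMM}. Apply these to the two factors in Theorem \ref{main}(ii) and take direct sums.

By Bourgain's theorem \cite{B}, every embedding of the complete binary tree with $n$ vertices into Hilbert space has distortion at least $c\sqrt{\log\log n}$. All these trees embed with bounded distortion into an orbit of a Schottky group in the hyperbolic plane.
\end{proof}

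We turn to the analytic meaning of Theorem \ref{model}. The quasiconformal Jacobian problem asks which weights are comparable to the Jacobian $J_f$ of a quasiconformal map \cite{BHS}. The Bonk--Lang theorem covers the weights $e^{2u}$ where $u$ is the logarithmic potential of a finite positive measure, with constants depending on the mass. This cannot extend to all subharmonic $u$, since quasiconformal Jacobians on $\C$ are doubling. Once branching is allowed, no restriction is left.

\begin{theorem}\label{jac}
Let $u\not\equiv-\infty$ be subharmonic in a simply connected domain $D\subset\C$, and let $L=6000$. There is a locally Lipschitz map $f:D\to\C$ with
\begin{equation}\label{qr}
\|Df\|\le Le^u\quad\hbox{and}\quad J_f\ge L^{-2}e^{2u}\quad\hbox{a.e. in } D.
\end{equation}
In particular, $f$ is $L^4$-quasiregular and $L^{-2}e^{2u}\le J_f\le L^2e^{2u}$ a.e.
\end{theorem}

\begin{proof}
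Suppose first that $D=\C$ and that $u$ is smooth and bounded below. Then $(\C,e^u|dz|)$ is a Cartan--Hadamard surface. Take $f=F\circ h$, with $F$ and $h$ as in Theorem \ref{model}. Almost everywhere, both singular values of $Df$ lie between $e^u/L$ and $Le^u$. Since $h$ is a homeomorphism, $J_f$ has constant sign a.e. So (\ref{qr}) holds for $f$ or for $\bar f$.

In general, a conformal change of variable $\psi$ replaces $u$ by $u\circ\psi+\log|\psi'|$. We may thus assume that $D=\{|z|<R\}$, where $R\le\infty$. Take $r_k<s_k<r_{k+1}$ increasing to $R$. By mollification there are smooth subharmonic functions $u_k$, defined near $\{|z|\le r_{k+1}\}$, which decrease to $u$. For large $M$, the regularized maximum of $u_k$ and $M(|z|^2-s_k^2)$ equals $u_k$ on $\{|z|\le r_k\}$ and equals the second function near $\{|z|=r_{k+1}\}$. It therefore extends to a smooth subharmonic function on $\C$ which is bounded below.

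The first case now provides maps $f_k$ with $f_k(0)=0$ and
$$\|Df_k\|\le Le^{u_k},\qquad J_{f_k}\ge L^{-2}e^{2u_k}\ge L^{-2}e^{2u}\quad\hbox{a.e. in }\{|z|<r_k\}.$$
These maps are locally uniformly Lipschitz. So a subsequence converges locally uniformly to a map $f$, and $\|Df\|\le Le^u$ a.e. Under such convergence $J_{f_k}\to J_f$ as distributions, which gives the second inequality in (\ref{qr}).
\end{proof}

\noindent{\bf Remark 1.} The constant in Theorem \ref{main}(iii) cannot be taken close to $1$. For a complete, simply connected minimal surface in $\R^3$, the limit in (\ref{area}) is an odd integer or $\infty$. An $L$-bi-Lipschitz homeomorphism changes this limit by a factor of at most $L^4$. A smoothed cone for which the limit is $\sqrt3$ thus forces $L\ge3^{1/8}$.

\medskip

\noindent{\bf Remark 2.} Our construction controls only the intrinsic metric of the minimal surface. We do not know which Cartan--Hadamard surfaces are bi-Lipschitz equivalent to {\it properly} immersed minimal surfaces. Nor do we know whether Theorem \ref{model} holds for all complete Riemannian planes with $\int K^+<2\pi$, with a constant depending only on $\int K^+$.

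\end{document}
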